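# On the monodromy of Hitchin's connection with six marked points

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

**1.1** We determine the monodromy group of Hitchin's connection for rank two parabolic bundles on the six-pointed line, with suitable weights, at every large level $k$ with $4\nmid k+2$.

Hitchin's connection [Hi] gives a projective representation of the mapping class group on each space of non-abelian theta functions. Van Geemen and de Jong [vGdJ] made it explicit in genus two, as a connection over the configuration space of six points. They computed its local monodromy and left open which representations of the braid group occur.

The local monodromy has finite order, so the kernel contains powers of all Dehn twists. The basic global question is whether these powers generate the kernel (see [Fu]). A related question is whether the image is arithmetic.

**1.2** Let $P=\pi_1(M_{0,6})$, and let $N_l\subset P$ be the normal subgroup generated by the $l$-th powers of all Dehn twists. Give five of the points spin $1$ and the sixth spin $2$. For $k\ge7$ the bundle of theta functions has rank $15$. Its monodromy is a homomorphism $\rho_k:P\to PGL_{15}(\mathbf C)$.

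**Theorem.** *Let $l\ge 9$ be odd, and let $k+2=l$ or $k+2=2l$.*

1. *The kernel of $\rho_k$ is $N_l$.*
2. *A Galois conjugate of $\rho_k$ embeds $P/N_l$ discretely and quasi-isometrically in $PU(7,8)$.*
3. *The group $P/N_l$ acts properly and cocompactly on a contractible complex threefold. The image of $\rho_k$ has infinite index in the arithmetic unitary group containing it.*

In 5.2 we deduce a statement about closed curves of genus at least five. We also show that the spin one $R$-matrix gives a faithful representation of the braid group $B_5$.

**1.3** Asymptotic faithfulness [An, FWW] and density of the image (see [DGS]) are known in great generality. Neither identifies the kernel at a given level.

The earlier determinations of the kernel known to us, in cases with infinite image, rest on uniformization by a ball. They concern triangle groups [FK] and a few cases with $k+2=5$ [DeM], in the tradition of Deligne and Mostow [DM]. Our base has dimension three, the level is unbounded, and the period domain is not a symmetric space.

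**1.4** In Section 2 we prove that certain variations of Hodge structure of weight three have discrete and faithful monodromy. The underlying principle is that a complete spacelike submanifold of maximal dimension in a pseudo-hyperbolic space is embedded. It goes back to Mess [Me]; see also [CTT]. Filip [Fi] used gradient flows for related results on real variations of weight three over curves. Our base is too small to apply the principle directly, so we replace it by a bundle of balls. A Schwarz lemma shows that this bundle is spacelike.

In Section 3 we put a Hodge structure on a Galois conjugate of $\rho_k$, over a cover of the orbifold compactification studied in [EF]. Obtaining Hodge structures on conformal blocks from rigidity, and computing them on boundary strata, follows Godfard [Go]. In Section 4 we read off the Hodge numbers from the local monodromy and verify the criterion.

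**1.5** We do not determine the full kernel for closed surfaces, including the genus two case of [vGdJ]. The criterion needs weight at most three, and we have no substitute for it in higher weight.

Throughout, $e(x)=\exp(2\pi ix)$.

## 2 A criterion for faithfulness

### 2.1 Variations of Hodge structure

**2.1.1 Notation.** Let $X$ be a connected complex manifold and $V$ a vector space with a nondegenerate hermitian form $\langle\,,\rangle$. A *variation of Hodge structure* is a smooth orthogonal decomposition $V=\bigoplus_jE^j_x$, $x\in X$, with two properties. The form $(-1)^j\langle\,,\rangle$ is positive on $E^j$. The trivial connection decomposes as
$$d=D+\theta+\theta^*,$$
where $D$ preserves each $E^j$, the $(1,0)$-form $\theta$ maps $E^j$ to $E^{j+1}$, and the $(0,1)$-form $\theta^*$ maps $E^{j+1}$ to $E^j$. We call $j$ the *height*.

Changing the sign of the form on the odd pieces gives the Hodge metric $h$, with norm $|\cdot|_x$. Then $D$ is the Chern connection of a holomorphic structure on each $E^j$. The field $\theta$ is holomorphic, its components $\theta_u$ commute, and $\theta^*_u$ is the $h$-adjoint of $\theta_u$. The bundles $F^j=\bigoplus_{i\le j}E^i$ are holomorphic subbundles of $V\otimes\mathcal O_X$.

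Let $s$ be a holomorphic section of $E^j$ with $|s|=1$ and $Ds=0$ at a point. Flatness of $d$ gives Griffiths' curvature formula at that point:
$$\partial_u\bar\partial_u\log|s|^2=|\theta_u^*s|^2-|\theta_us|^2.\tag{1}$$

**2.1.2 Theorem.** *Let a group $\Gamma$ act faithfully, properly and cocompactly on $X$, and let $\rho:\Gamma\to PU(V)$ be a homomorphism. Suppose that $V=E^0\oplus E^1\oplus E^2\oplus E^3$ is an equivariant variation of Hodge structure, that $E^0$ has rank one, and that*
$$\theta:T_X\otimes E^0\longrightarrow E^1$$
*is an isomorphism. Then $X$ is contractible, and $\rho$ is injective, discrete and a quasi-isometric embedding.*

We keep these hypotheses for the rest of the section. Write $e_0$ for a unit vector in $E^0$, and give $X$ the metric $|u|=|\theta_ue_0|$. This metric is $\Gamma$-invariant, hence complete.

### 2.2 A Schwarz lemma

**2.2.1 Lemma.** *For $u\in T_X$ and $w\in E^3$ one has $|\theta_u^*w|\le|u|\,|w|$.*

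*Proof.* By cocompactness, $|\theta_u^*w|^2$ attains a maximum $c$ over unit vectors $u,w$. We may assume $c>0$. Fix a maximizing pair and put
$$y=c^{-1/2}\theta_u^*w\in E^2,\qquad b=|\theta_u^2e_0|^2 .$$
Then $|y|=1$ and $|\theta_uy|^2\ge c$.

Extend $u$, $y$ and the functional $w^*=h(\cdot,w)$ to local holomorphic sections whose covariant derivatives vanish at the point. The function
$$\psi=\log|w^*(\theta_uy)|^2-\log|u|^2-\log|y|^2-\log|w^*|^2$$
has a local maximum there, and its first term is pluriharmonic. Since $T_X=\operatorname{Hom}(E^0,E^1)$ isometrically, (1) gives $\partial_u\bar\partial_u\log|u|^2=2-b$. Treating the last two terms in the same way, we get
$$0\ge\partial_u\bar\partial_u\psi=-(2-b)-|\theta_u^*y|^2+|\theta_uy|^2+c\ \ge\ 2c-2+b-|\theta_u^*y|^2 .$$

It remains to prove $|\theta_u^*y|^2\le b$. Every unit vector of $E^1$ has the form $\theta_ze_0$ with $|z|=1$. Since $\theta_u$ and $\theta_z$ commute,
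$$|h(\theta_ze_0,\theta_u^*y)|=c^{-1/2}|h(\theta_u^2\theta_ze_0,w)|=c^{-1/2}|h(\theta_u^2e_0,\theta_z^*w)|\le\sqrt b .$$
Hence $c\le1$. QED

### 2.3 The bundle of balls

**2.3.1** Let $Y$ be the manifold of pairs $(x,[v])$, where $[v]$ is a positive line in $E^0_x\oplus E^3_x$. It is a bundle of complex balls over $X$. Normalize $v=v^0+v^3$ by $|v^0|^2-|v^3|^2=1$.

A tangent vector to $Y$, lying over a vector of $X$ with $(1,0)$-part $u$, determines
$$\dot v=\theta_uv^0+\theta_u^*v^3+Dv\ \in v^\perp .$$
The three terms are orthogonal. The last lies in the negative definite space $(E^0\oplus E^3)\cap v^\perp$. By Lemma 2.2.1,
$$-\langle\dot v,\dot v\rangle=|u|^2|v^0|^2-|\theta_u^*v^3|^2-\langle Dv,Dv\rangle\ \ge\ |u|^2-\langle Dv,Dv\rangle .\tag{2}$$
The right side is a complete metric on $Y$. Indeed, the base and the hyperbolic fibres are complete, and parallel transport by $D$ is an isometry between fibres.

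Thus the left side of (2) is a complete Riemannian metric, which we use from now on. The real dimension of $Y$ is $2\operatorname{rk}(E^1\oplus E^3)$. So its tangent space is a *maximal* negative subspace of $v^\perp$ for $\operatorname{Re}\langle\,,\rangle$, and its orthogonal complement in $v^\perp$ is positive definite.

**2.3.2 Proof of Theorem 2.1.2.** Fix $x_1\in X$, and let $J$ act by $(-1)^j$ on $E^j_{x_1}$. Define a function on $Y$ by
$$f(x,[v])=\langle Jv,v\rangle=|v|^2_{x_1}\ge1 .$$
The vector $z=Jv-fv$ lies in $v^\perp$ and satisfies
$$\langle z,z\rangle=1-f^2,\qquad df(\dot v)=2\operatorname{Re}\langle z,\dot v\rangle .$$
The normal component of $z$ has nonnegative square, so $|df|^2\ge4(f^2-1)$. If we write $f=\cosh2\varrho$, this says that $|d\varrho|\ge1$ wherever $\varrho>0$.

Consequently a descending gradient line of $f$ has length at most the initial value of $\varrho$. By completeness it converges to a critical point, where $f=1$.

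We also have $f=1+2|v_-|_{x_1}^2$, where $v_-$ is the component of $v$ in the $(-1)$-eigenspace of $J$. The map $\dot v\mapsto\dot v_-$ is injective on negative subspaces. Hence every point with $f=1$ is a nondegenerate minimum.

The basins of these minima are open and cover the connected manifold $Y$. So there is only one minimum, namely $(x_1,E^0_{x_1})$. Thus $Y$, and therefore $X$, is contractible.

By (2), the projection $Y\to X$ does not increase lengths. We conclude that
$$|e_0(x)|^2_{x_1}\ge\cosh 2\operatorname{dist}(x,x_1)\qquad(x,x_1\in X).$$
Taking $x=\gamma x_1$ gives
$$\|\rho(\gamma)\|_{x_1}^2\ge\cosh2\operatorname{dist}(\gamma x_1,x_1).$$
As the action is proper and cocompact, $\rho$ is discrete and a quasi-isometric embedding. If $\rho(\gamma)=1$, then $\gamma$ fixes every $x_1$, so $\gamma=1$. QED

## 3 The flat connection

### 3.1 The representation

**3.1.1** Hitchin's connection agrees projectively with the connection on conformal blocks ([La]; with marked points, [BiMW, AH]). Its monodromy is therefore given by the fusion category of quantum $sl_2$ at level $k$ (see [BK]). We recall the standard description.

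Put $q=e(x)$ with $x=1/(k+2)$. Let $\sigma_1,\dots,\sigma_4$ generate $B_5$, and let $c_i$ be the full twist of the first $i$ strands. Then $P$ is the pure subgroup of $B_5/\langle c_5\rangle$, and each of its Dehn twists is conjugate to $c_2$, $c_3$ or $c_4$.

The representation extends to a linear representation $V$ of $B_5$, defined over $\mathbf Q(q)$. It has a basis indexed by sequences of spins
$$j_1=1,\ j_2,\ j_3,\ j_4,\ j_5=2,$$
in which $j_{i+1}$ occurs in $j_i\otimes1$. For $k\ge7$ all $15$ such sequences are admissible. We abbreviate a sequence to the word $j_2j_3j_4$. The following facts will be used.

* The rescaled twist $\tilde c_i=q^{2i}c_i$ is diagonal, with eigenvalue $q^{j_i(j_i+1)}$.
* For $2\le i\le4$, fix all spins except $j_i$. This gives a subspace $B(a,b)$, where $\{a,b\}=\{j_{i-1},j_{i+1}\}$, which is stable under $c_i$ and $\sigma_i$. We call it a *block*.
* The eigenvalues of $\sigma_i$ are $q,-q^{-1}$ on a block of rank two, and $q,-q^{-1},q^{-2}$ on a block of rank three.
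* The action factors through the Birman–Murakami–Wenzl algebra [We]. This algebra is finite dimensional. Apart from commutation of distant generators, its relations involve only two adjacent $\sigma_i$.

**3.1.2 The Galois conjugate.** Put $\nu=1/(4l)\le1/36$. One of the two numbers $e(\frac14\pm\nu)$ has order $l$, and the other has order $2l$. After a Galois conjugation, which does not change the kernel, we may assume
$$x=\tfrac14+\nu\quad(\text{case }+)\qquad\text{or}\qquad x=\tfrac14-\nu\quad(\text{case }-).$$
Since $q^{2l}=1$, we have $\tilde c_i^{\,l}=1$. So we obtain a projective representation $\rho$ of
$$\Gamma=(B_5/\langle c_5\rangle)/N_l .$$

### 3.2 The blocks

**3.2.1** The braid relations give $(c_i\sigma_i)^2=c_{i-1}c_{i+1}$. Hence on $B(a,b)$,
$$(\tilde c_i\sigma_i)^2=\zeta^2,\qquad \zeta=q^{(a(a+1)+b(b+1))/2}.$$
For the blocks $B(1,1)$, $B(1,2)$, $B(2,2)$ and $B(2,3)$, the eigenvalues above give $\det(\zeta^{-1}\tilde c_i\sigma_i)=-1$. This involution is not scalar, because $\tilde c_i^{\,l}$ is scalar and $\sigma_i^l$ is not. So it is a reflection. In rank two the same holds with $-\zeta$ in place of $\zeta$.

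Put $A=\tilde c_i$ and $B=\zeta\sigma_i^{-1}$, and write their eigenvalues as $e(\alpha_r)$ and $e(\beta_r)$. With a suitable sign of $\zeta$ in rank two, they are as follows. The spins $j_i$ are listed in the order of the $\alpha_r$. The last column is $\ell=\alpha_1+1-\beta_n$, where $n$ is the rank.

*Case $+$.*

| block | $j_i$ | $\alpha$ | $\beta$ | $\ell$ |
|---|---|---|---|---|
| $B(1,1)$ | $1,2,0$ | $\frac12+2\nu,\ \frac12+6\nu,\ 1$ | $1+4\nu,\ \frac54+\nu,\ \frac54+3\nu$ | $\frac14-\nu$ |
| $B(1,2)$ | $1,2$ | $\frac12+2\nu,\ \frac12+6\nu$ | $\frac54+3\nu,\ \frac54+5\nu$ | $\frac14-3\nu$ |
| $B(2,2)$ | $1,2,3$ | $\frac12+2\nu,\ \frac12+6\nu,\ 1+12\nu$ | $1+8\nu,\ \frac54+5\nu,\ \frac54+7\nu$ | $\frac14-5\nu$ |
| $B(2,3)$ | $3,2$ | $12\nu,\ \frac12+6\nu$ | $1+8\nu,\ 1+10\nu$ | $2\nu$ |

*Case $-$.*

| block | $j_i$ | $\alpha$ | $\beta$ | $\ell$ |
|---|---|---|---|---|
| $B(2,2)$ | $2,1,3$ | $\frac12-6\nu,\ \frac12-2\nu,\ 1-12\nu$ | $1-8\nu,\ \frac54-7\nu,\ \frac54-5\nu$ | $\frac14-\nu$ |
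| $B(1,2)$ | $2,1$ | $\frac12-6\nu,\ \frac12-2\nu$ | $\frac54-5\nu,\ \frac54-3\nu$ | $\frac14-3\nu$ |
| $B(1,1)$ | $2,1,0$ | $\frac12-6\nu,\ \frac12-2\nu,\ 1$ | $1-4\nu,\ \frac54-3\nu,\ \frac54-\nu$ | $\frac14-5\nu$ |
| $B(2,3)$ | $2,3$ | $\frac12-6\nu,\ 1-12\nu$ | $\frac32-10\nu,\ \frac32-8\nu$ | $2\nu$ |

In every row the $\alpha_r$ increase, the $\beta_r$ increase, and $\sum\beta_r-\sum\alpha_r=\frac32$. The $2n$ numbers are distinct and lie in $[\alpha_1,\alpha_1+1)$.

**3.2.2** A pair $A,B$ with no common eigenvalue, such that $AB^{-1}$ is a reflection, is irreducible. It is determined up to conjugacy by its eigenvalues, and it is the monodromy of a hypergeometric equation (Levelt's theorem, [BH, §3]). It is also cohomologically rigid, since its index of rigidity is $-n^2+2n+((n-1)^2+1)=2$.

The numbers $q^{j(j+1)}$, $0\le j\le3$, are distinct. So the twists $c_2,c_3,c_4$ separate the $15$ basis lines. Any two of these lines are joined by a chain of blocks, as the list in 4.2 shows. Hence $V$ is irreducible.

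### 3.3 The base

**3.3.1** Adjoin to the function field of $M_{0,6}$ the $l$-th roots of all cross-ratios, and let $Z$ be the normalization of $\overline M_{0,6}$ in this field. The boundary of $\overline M_{0,6}$ has normal crossings, and cross-ratios provide local equations for its branches. Therefore $Z$ is smooth and projective, and it is ramified to order $l$ along each boundary divisor.

Let $X$ be the universal cover of $Z$. By van Kampen's theorem, $\Gamma$ acts faithfully and properly on $X$, with quotient $\overline M_{0,6}/S_5$.

There is a point $x_0\in X$ with local coordinates $z_2,z_3,z_4$ such that $c_i$ multiplies $z_i$ by $e(1/l)$ and fixes the other two coordinates. The $z_i$-axis extends to a smooth curve $C_i$, which is fixed pointwise by the other two twists. It lies over a boundary curve $\overline C_i\cong\overline M_{0,4}$.

The group $\langle c_i,\sigma_i\rangle$ preserves $C_i$. The quotient is $\overline C_i$ modulo the transposition $(i\ i{+}1)$. This is an orbifold line $T$ with points $0,\infty,1$ of orders $l,2l,2$. The elements $c_i$ and $\sigma_i$ are the positive rotations at $0$ and $\infty$.

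**3.3.2 Degrees.** Degrees of equivariant bundles on $C_i$ will be computed on $T$, by integrating curvature over a fundamental domain. The tangent bundle of $C_i$ has degree $-\chi$, where $\chi=\frac12-6\nu$.

The normal bundle of $\overline C_i$ is a sum of two line bundles, one for each node. The summand for $c_j$ has degree $-1$ if $|i-j|=1$, and degree $0$ otherwise. Taking $l$-th roots and dividing by the transposition, we get
$$\deg T_X|_{C_i}=-\chi-2\nu\,n_i,\qquad (n_2,n_3,n_4)=(1,2,1).\tag{3}$$

### 3.4 The Hodge structure

**3.4.1 Proposition.** *The representation $\rho$ underlies an equivariant variation of Hodge structure on $X$.*

*Proof.* We use Simpson's argument for rigid local systems [Si, §4]. Regard $V\times X$ as a $B_5$-equivariant flat bundle. The kernel of $B_5\to\Gamma$ acts by roots of unity.

As $V$ is irreducible and $Z$ is projective, there is an equivariant harmonic metric [Co], and it defines a Higgs bundle $(E,\theta)$. For $|\lambda|=1$, the connection $D+\lambda\theta+\bar\lambda\theta^*$ is flat. It gives a representation $V_\lambda$ of $B_5$, continuous in $\lambda$, on which the kernel acts by the same scalars.

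For $\lambda=1$, each eigenspace of $c_3$ is, as a $B_3$-module, a sum of copies of one block $B(1,j)$. By 3.2.2 this block is cohomologically rigid, even for the finite index subgroup $\langle c_2,\sigma_2\rangle$. (For blocks of rank one this is clear.) Thus $V_\lambda\cong V$ as $B_3$-modules for $\lambda$ near $1$.

All pairs of adjacent generators are conjugate, so $V_\lambda$ satisfies the Birman–Murakami–Wenzl relations. A finite dimensional algebra has only finitely many irreducible characters. Hence $V_\lambda\cong V$ as $B_5$-modules for $\lambda$ near $1$.

Therefore $(E,\theta)\cong(E,\lambda\theta)$ equivariantly, for some $\lambda$ that is not a root of unity. The generalized eigenspaces of such an isomorphism give the Hodge decomposition [Si, Lemma 4.1 and Corollary 4.2]. QED

The twists $c_2,c_3,c_4$ fix $x_0$, so each basis line lies in a single $E^j_{x_0}$ and has a height. For the same reason, the blocks in which $j_i$ varies are subvariations over $C_i$.

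## 4 Local monodromy

### 4.1 Hodge structures on the blocks

**4.1.1 Lemma.** *Let $R$ be a block in either table, with its heights shifted to begin at $0$.*

1. *The piece $E^0(R)$ is a line bundle of degree $\ell$.*
2. *In rows $1,2,3,4$, the basis lines, in the order listed, have heights*
$$(0,1,2),\qquad(0,1),\qquad(0,1,1),\qquad(0,1).$$
3. *In the first three rows, $\theta:T_{C_i}\otimes E^0(R)\to E^1(R)$ vanishes nowhere.*

*Proof.* We work on the universal cover of $T$. By 3.2.2, $R$ is the monodromy of the hypergeometric equation with exponents $\alpha_r$ at $0$ and $1-\beta_r$ at $\infty$. Its exponents at $1$ are $0,\dots,n-2$ and $\sum\beta_r-\sum\alpha_r-1=\frac12$.

A basis of solutions gives a multivalued section of $R$ with no zeros outside the three special points. It spans an equivariant holomorphic line subbundle $L$. The degree of $L$ is the sum of the smallest exponents, so $\deg L=\ell>0$. At $x_0$, the osculating flag of $L$ is spanned by the eigenlines of $A$ in the order listed.

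In the first three rows, the two smallest exponents at $0,\infty,1$ differ by $\frac1l,\frac1{2l},\frac12$. So $L$ defines an immersion into $\mathbf P(R)$. It remains to show that $L=E^0$ and to count the Hodge pieces.

We use two standard consequences of (1). A $\theta$-stable equivariant subsheaf of $\bigoplus E^j$ has degree $\le0$. If an irreducible variation has several pieces, the first has positive degree and the last has negative degree.

Take $j$ minimal with $L\subset F^j$, and let $L'\cong L$ be the image of $L$ in $E^j$. Since $\ell>0$, we have $\theta L'\ne0$. In rank two this gives $L=E^0$, which settles rows 2 and 4.

In row 1, the sheaf $L'\oplus\theta(T_{C_i}\otimes L')$ has degree $2\ell-\chi=4\nu>0$. So $\theta^2L'\neq0$. There are thus three pieces, and the Hodge flag is the osculating flag of $L$.

In row 3 we have
$$\alpha_1<\alpha_2<\beta_1<\alpha_3<\beta_2<\beta_3,\qquad(\alpha_3-\alpha_2)+(\beta_2-\beta_1)=\tfrac34+3\nu<1 .$$
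Taking residues in $\det(z-B)/\det(z-A)$ shows that, up to a common sign, the hermitian form on the eigenline of $\alpha_r$ has the sign of
$$\prod_s\sin\pi(\alpha_r-\beta_s)\Big/\prod_{s\ne r}\sin\pi(\alpha_r-\alpha_s)$$
(see [BH, §4]). Hence the line of $\alpha_1$ has sign opposite to the other two eigenlines of $A$. By symmetry, the line of $\beta_3$ has sign opposite to the other two eigenlines of $B$.

Suppose there were three pieces. Then $E^1$ would be the $\alpha_1$-line at $0$ and the $\beta_3$-line at $\infty$. Equivariance of the nonzero map $T_{C_i}\otimes E^j\to E^{j+1}$ gives
$$\deg E^{j+1}-\deg E^j\ge-1+d_0^j+d_\infty^j+d_1^j ,$$
where $d_y^j\in(0,1]$ is the difference of the local exponents of $E^{j+1}$ and $E^j$ at $y$. Summed over $j=0,1$, the contributions of $0$, $\infty$ and $1$ are at least
$$1-(\alpha_3-\alpha_2),\qquad 1-(\beta_2-\beta_1),\qquad 1 .$$
So $\deg E^2>\deg E^0$, a contradiction.

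There are therefore two pieces, and $L\subset E^0$. The space $E^0_{x_0}$ is definite, stable under $A$, and contains the $\alpha_1$-line. So it equals that line, and $L=E^0$. QED

### 4.2 The Hodge numbers

Put $p=1$ in case $+$ and $p=2$ in case $-$, and let $p'=3-p$. Normalize the heights so that the word $ppp$ has height $0$. Change one spin at a time and apply Lemma 4.1.1, remembering that $j_1=1$ and $j_5=2$. This gives:

| height | case $+$ | case $-$ |
|---|---|---|
| $0$ | $111$ | $222$ |
| $1$ | $211,\ 121,\ 112$ | $122,\ 212,\ 221$ |
| $2$ | $011,\ 101,\ 221,\ 212,\ 122,\ 123,\ 233$ | $232,\ 223,\ 112,\ 012,\ 121,\ 211$ |
| $3$ | $012,\ 222,\ 232,\ 223$ | $111,\ 011,\ 101,\ 123,\ 233$ |

For example, in case $+$ the chain $111,112,212,232,233$ passes through the blocks $B(1,2)$, $B(1,1)$, $B(2,2)$, $B(2,3)$. The height changes by $+1,+1,+1,-1$.

Thus $V$ has four Hodge pieces, of ranks $(1,3,7,4)$ or $(1,3,6,5)$. Up to sign, its form has signature $(7,8)$.

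### 4.3 The Kodaira–Spencer map

**4.3.1 Proposition.** *The map $\theta:T_X\otimes E^0\to E^1$ is an isomorphism on all of $X$.*

*Proof.* By Lemma 4.1.1, at $x_0$ the tangent line to $C_i$ maps onto the basis line obtained from $ppp$ by replacing $j_i$ with $p'$. These three lines span $E^1_{x_0}$. So $\det\theta\neq0$ at $x_0$.

Next we compute the degree of $\operatorname{Hom}(E^0,E^1)$ on $C_i$. There $E^1$ is a sum of three line bundles, lying in different blocks. The one in the block of $E^0$ contributes $-\chi$, by Lemma 4.1.1(3). Each of the other two is the first Hodge piece of its block, since its word has $j_i=p$.

For $a,b\in\{1,2\}$, the tables give
$$\ell(B(a,b))=\tfrac14-\nu-2\nu\cdot(\text{the number of entries of }(a,b)\text{ equal to }p').$$
So changing a spin adjacent to $j_i$ contributes $-2\nu$, and changing a non-adjacent spin contributes $0$. The total is $-\chi-2\nu n_i$, which equals $\deg T_X|_{C_i}$ by (3).

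Hence $\det\theta|_{C_i}$ is a nonzero invariant section of a line bundle of degree zero, and it has no zeros.

The zero set of $\det\theta$ is $\Gamma$-invariant. Its image is an $S_5$-invariant effective divisor $W$ on $\overline M_{0,6}$, disjoint from the three curves $\overline C_i$.

For $s=2,3,4$, let $D_s$ be the sum of the boundary divisors along which $s$ of the first five points collide. Boundary divisors generate the Picard group [Ke], so $W$ is a rational combination of $D_2,D_3,D_4$. The intersection matrix is
$$(\overline C_i\cdot D_s)=\begin{pmatrix}3&-1&0\\0&2&-1\\1&-1&2\end{pmatrix},$$
with determinant $10$. So $W$ is numerically trivial. An effective numerically trivial divisor on a projective variety is zero. QED

## 5 Results

### 5.1 Proof of the Theorem

By 3.4.1, 4.2 and 4.3.1, Theorem 2.1.2 applies to $\rho:\Gamma\to PU(7,8)$. Thus $\rho$ is injective, discrete and a quasi-isometric embedding, and $X$ is contractible. Since $P/N_l$ has finite index in $\Gamma$, this proves parts 1 and 2 and the first assertion of part 3.

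The monodromy preserves a lattice over a ring of cyclotomic integers, coming from the integral form of the quantum group. It also preserves a hermitian form. So it lies in an arithmetic unitary group. This group is a lattice in a product of real Lie groups, one factor being $PU(7,8)$. By Borel–Serre, its virtual cohomological dimension is at least $2\cdot7\cdot8-7$. That of $P/N_l$ is $6$, so the index is infinite. QED

### 5.2 Two consequences

**5.2.1 Corollary.** *Let $k$ and $l$ be as in the Theorem. Let $S$ be a six-holed sphere with connected complement in a closed surface of genus $g\ge5$. Suppose that a mapping class of $S$ has trivial projective monodromy for Hitchin's connection in rank two, genus $g$ and level $k$. Then it is a product of $l$-th powers of Dehn twists in $S$ and of twists along $\partial S$.*

*Proof.* By the factorization rule, the space of theta functions has a summand $V\otimes V'$. Here $V'$ is the space attached to the complement of $S$ with spins $(1,1,1,1,1,2)$, and $V'\ne0$. The mapping class acts on this summand through $V$. So its image in $P$ lies in $\ker\rho_k=N_l$. The kernel of the map to $P$ is generated by the boundary twists. QED

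**5.2.2 Corollary.** *For transcendental $q$, the $R$-matrix of the three dimensional representation of $U_q(sl_2)$ defines a faithful representation of $B_5$.*

*Proof.* A braid in the kernel acts trivially for every value of $q$. Taking $q=1$ shows that it is pure. By the Theorem, its image in $P$ lies in $N_{3^n}$ for all $n\ge2$.

The group $P$ is a direct factor of the pure braid group. It is therefore residually torsion-free nilpotent [FR], and hence residually a finite $3$-group. So $\bigcap_nN_{3^n}=1$, and the braid is a power of $c_5$. As $c_5$ acts on $V$ by $q^{-4}$, this power is trivial. QED

## References

[An] J. E. Andersen, *Asymptotic faithfulness of the quantum SU(n) representations of the mapping class groups*, Ann. of Math. 163 (2006).

[AH] J. E. Andersen, T. Henke, *The Hitchin and Knizhnik–Zamolodchikov connections are projectively equivalent in the genus zero case*, arXiv:2605.20097.

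[BK] B. Bakalov, A. Kirillov Jr., *Lectures on tensor categories and modular functors*, AMS, 2001.

[BH] F. Beukers, G. Heckman, *Monodromy for the hypergeometric function ${}_nF_{n-1}$*, Invent. Math. 95 (1989).

[BiMW] I. Biswas, S. Mukhopadhyay, R. Wentworth, *Geometrization of the TUY/Hitchin/KZ connection*, Comm. Math. Phys. (2024).

[CTT] B. Collier, N. Tholozan, J. Toulisse, *The geometry of maximal representations of surface groups into $SO_0(2,n)$*, Duke Math. J. 168 (2019).

[Co] K. Corlette, *Flat G-bundles with canonical metrics*, J. Differential Geom. 28 (1988).

[DM] P. Deligne, G. D. Mostow, *Monodromy of hypergeometric functions and non-lattice integral monodromy*, Publ. Math. IHÉS 63 (1986).

[DeM] B. Deroin, J. Marché, *Toledo invariants of topological quantum field theories*, arXiv:2207.09952.

[DGS] R. Detcherry, P. Godfard, R. Santharoubane, *On the density and surjectivity of SO(3)-Witten–Reshetikhin–Turaev quantum representations*, arXiv:2607.09633.

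[EF] P. Eyssidieux, L. Funar, *Orbifold Kähler groups related to mapping class groups*, arXiv:2112.06726.

[FR] M. Falk, R. Randell, *Pure braid groups and products of free groups*, Contemp. Math. 78 (1988).

[Fi] S. Filip, *Uniformization of some weight 3 variations of Hodge structure, the Anosov property, and Lyapunov exponents*, preprint, 2021.

[FWW] M. Freedman, K. Walker, Z. Wang, *Quantum SU(2) faithfully detects mapping class groups modulo center*, Geom. Topol. 6 (2002).

[Fu] L. Funar, *On mapping class group quotients by powers of Dehn twists and their representations*, arXiv:2009.05961.

[FK] L. Funar, T. Kohno, *On Burau's representations at roots of unity*, Geom. Dedicata 169 (2014).

[vGdJ] B. van Geemen, A. J. de Jong, *On Hitchin's connection*, J. Amer. Math. Soc. 11 (1998).

[Go] P. Godfard, *Hodge structures on conformal blocks*, preprint, 2024.

[Hi] N. Hitchin, *Flat connections and geometric quantization*, Comm. Math. Phys. 131 (1990).

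[Ke] S. Keel, *Intersection theory of moduli space of stable n-pointed curves of genus zero*, Trans. Amer. Math. Soc. 330 (1992).

[La] Y. Laszlo, *Hitchin's and WZW connections are the same*, J. Differential Geom. 49 (1998).

[Me] G. Mess, *Lorentz spacetimes of constant curvature*, Geom. Dedicata 126 (2007).

[Si] C. Simpson, *Higgs bundles and local systems*, Publ. Math. IHÉS 75 (1992).

[We] H. Wenzl, *Quantum groups and subfactors of type B, C, and D*, Comm. Math. Phys. 133 (1990).
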